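# Global well-posedness of the Navier–Stokes equations in the half-plane for arbitrary non-decaying data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes equations in the half-plane with the no-slip condition have a unique global mild solution for every bounded solenoidal initial velocity, and more generally for every uniformly locally square integrable one. No smallness, decay or periodicity is assumed. The proof does not use the vorticity equation, and it gives the same result for the viscous resistive MHD equations. In three dimensions it gives global suitable weak solutions whenever the initial energy in cubes of side $R\ge1$ is $O(R^2)$. This includes layers with no decay along the wall.

## 1. Introduction

Let $n\in\{2,3\}$, $H=\{x=(x',x_n):x_n>0\}$ and $\Sigma=\partial H$. We consider

$$
\begin{aligned}
&\partial_tu-\Delta u+\nabla p=-u\cdot\nabla u+b\cdot\nabla b,\qquad \operatorname{div}u=0,\\
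&\partial_tb-\Delta b=-u\cdot\nabla b+b\cdot\nabla u,\qquad\qquad\ \operatorname{div}b=0,\\
&u=0,\quad b_n=0,\quad \partial_nb'=0\quad\text{on }\Sigma .
\end{aligned}\tag{1.1}
$$

The main case is $b=0$, the Navier–Stokes system. We write $U=(u,b)$.

### Known results

In the whole plane, Giga, Matsui and Sawada [10] proved that every bounded solenoidal velocity generates a global Navier–Stokes flow. Basson [4] treated data in $L^2_{\rm uloc}$, and Zelik [23] and Gallay [9] obtained polynomial growth bounds. This theory rests on the maximum principle for the vorticity, which gives no bound when a no-slip wall produces vorticity.

Exterior domains were treated by Maremonti and Shimizu [17], using the compactness of the boundary. Strips were treated by Anthony and Zelik [2].

In the half-plane, only local existence has been known for general non-decaying data. See Bae and Jin [3] for $L^\infty$, and Maekawa, Miura and Prange [15] for $L^q_{\rm uloc}$, with smallness when $q=2$. Kang, Lai, Lai and Tsai [11, 12] developed the local theory from pointwise Green tensor bounds and extended it to weighted spaces and to (1.1).

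Global solvability in the half-plane is stated as an open problem by Abe [1, Introduction], who proves it when $u_0\in L^\infty$ and $\nabla u_0\in L^2$. To my knowledge, the best result for non-decaying data is that of Maremonti and Shimizu [18]. It requires $u_0\in L^\infty$, $u_0|_\Sigma=0$, and $\nabla u_0\in L^q$ for some finite $q>2$.

In three dimensions, global weak solutions of infinite energy are known under any of the following assumptions:

- the local energy decays at infinity [14, 16];
- the oscillation or the gradient decays [13, 18];
- the energy in balls of radius $R$ is $o(R^2)$.

The last condition was used by Bradshaw and Tsai [7], uniformly in the centre of the ball. For balls with a fixed centre, it was used by Bradshaw, Kukavica and Tsai [6] in $\mathbb R^3$, and by Bradshaw, Kukavica and Ożański [5] in the half-space.

### New results

A field $a$ is *solenoidal* if $\int_Ha\cdot\nabla\varphi=0$ for all $\varphi\in C_c^\infty(\mathbb R^n)$. Let $\mathcal Q_R$ be the family of open axis-parallel cubes of side $R$ contained in $H$. Set

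$$
\|a\|_{\rm ul}=\sup_{Q\in\mathcal Q_1}\|a\|_{L^2(Q)},\qquad
\|a\|_{\mathcal M}=\sup_{R\ge1}\sup_{Q\in\mathcal Q_R}R^{-1}\|a\|_{L^2(Q)}.
$$

The first is the norm of $L^2_{\rm uloc}$. The two norms are equivalent when $n=2$. Also set

$$
E(U;R,T)=\sup_{Q\in\mathcal Q_R}\Big(\sup_{0\le t\le T}\|U(t)\|_{L^2(Q)}^2+\int_0^T\|\nabla U\|_{L^2(Q)}^2dt\Big),
$$

and, for a time interval $J$,

$$
[U]_{r,J}=\sup_{Q\in\mathcal Q_1}\|U\|_{L^r(Q\times J)}.
$$

Mild solutions are defined in Section 2.

**Theorem 1.** *Let $n=2$, let $u_0,b_0\in L^2_{\rm uloc}(H)$ be solenoidal, and put $M=1+\|U_0\|_{\rm ul}$.*

*(a) System (1.1) has a global mild solution $U$ with $U(t)\to U_0$ in $L^2_{\rm loc}(\overline H)$ as $t\to0$. If $b_0=0$, then $b=0$. For all $t,T>0$,*

$$
E(U;R,T)\le CM^2R^2\quad\text{whenever }R\ge CM^{16}e^{CM^2T},\tag{1.2}
$$

$$
\|U(t)\|_{L^\infty}\le t^{-1/2}\exp\exp\big(CM^2(1+t)\big).\tag{1.3}
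$$

*(b) For each $T$, it is the only mild solution on $(0,T)$ with $[U]_{4,(0,T)}<\infty$. In this norm it depends Lipschitz continuously on $U_0$ in bounded subsets of $L^2_{\rm uloc}$.*

*(c) If $U_0\in L^\infty$, then for all $t>0$,*

$$
\|U(t)\|_{L^\infty}\le\|U_0\|_{L^\infty}\exp\exp\big(C(1+t\|U_0\|_{L^\infty}^2)\big).
$$

The class in (b) contains all bounded mild solutions. Thus no bounded mild solution in the half-plane blows up in finite time, which settles the problem in [1].

**Theorem 2.** *Let $n=3$, and let $u_0$ be solenoidal with $M=1+\|u_0\|_{\mathcal M}<\infty$. The no-slip Navier–Stokes system has a global distributional solution $(u,p)$ with $p\in L^{5/4}_{\rm loc}([0,\infty);L^2_{\rm loc}(\overline H))$ and*

$$
E(u;R,T)\le CM^2R^2\quad\text{whenever }R\ge CM^{16}e^{CM^4T}.
$$

*It is a mild solution, it is weakly continuous in $L^2_{\rm loc}(\overline H)$, and it attains $u_0$ strongly in that space. It is suitable up to the boundary: for all $t>0$ and $0\le\phi\in C_c^\infty(\mathbb R^3\times\mathbb R)$,*

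$$
\int_H(\phi|u|^2)(t)+2\int_0^t\!\!\int_H\phi|\nabla u|^2\le\int_H\phi(0)|u_0|^2+\int_0^t\!\!\int_H\Big(|u|^2(\partial_t\phi+\Delta\phi)+(|u|^2+2p)\,u\cdot\nabla\phi\Big).
$$

Theorem 2 replaces the uniform $o(R^2)$ condition of [7] by $O(R^2)$. It covers every solenoidal field with $|u_0(x)|\le g(x_3)$ and $g\in L^2$, whatever its behaviour along the wall. Its class of data is not comparable with those of [5, 6, 13, 14, 16, 18], and it does not include all bounded data in three dimensions.

Both theorems also hold in the whole space (Section 8). For MHD, Theorem 1 appears to be new there too. The growth rates are not claimed to be sharp.

### Idea of the proof

Take $n=2$ and $M\sim1$, and ignore the pressure and lower-order terms. The usual local energy estimate is

$$
E\lesssim R^2+R^{-1}T^{1/2}E^{3/2}.
$$

It closes only for $T\lesssim1$, however large $R$ is.

We instead localize the energy at scale $R$ but interpolate on unit squares. With $A(t)=\|U(t)\|_{\rm ul}$, this gives

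$$
E\lesssim R^2+R^{-1}\Big(\int_0^TA^2\Big)^{1/2}E .
$$

Choose $R^2$ to be a large multiple of $1+\int_0^TA^2$. Since $A(T)^2\le E$, we obtain the *linear* inequality $A(T)^2\lesssim1+\int_0^TA^2$.

This argument needs a pressure estimate with no loss in $R$. The difficulty is the harmonic part of the pressure, which is driven by the wall shear. We represent the shear by Duhamel's formula over a time window of length $R^{-1/2}$, and show that its contribution is smaller than the main term by a power of $R$.

A localization scale that grows with time appears in [9, 23], together with vorticity bounds, and in the work of Fritz and Dobrushin [8] on infinite particle systems. Vasseur and Yang [22] controlled an averaged wall shear by the dissipation, using a different method. Our shear formula uses a combination of velocity components due to Ukai [21].

Constants $C$ depend only on $n$ unless indicated otherwise. For a cube $Q$, $3Q$ denotes the concentric cube with three times the side.

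## 2. Preliminaries

### Mild solutions

Let $G$ be the Green tensor of the Stokes system in $H$, and let $\breve G$ be Solonnikov's Green tensor for solenoidal data. Let $G^{(i)}$ be the Neumann heat kernel if $i<n$ and the Dirichlet heat kernel if $i=n$. As in [12], the integral form of (1.1) is

$$
\begin{aligned}
u_i(x,t)&=\int_H\breve G_{ij}(x,y,t)u_{0j}(y)\,dy+\int_0^t\!\!\int_H\partial_{y_k}G_{ij}(x,y,t-s)(u_ku_j-b_kb_j)(y,s)\,dy\,ds,\\
b_i(x,t)&=\int_HG^{(i)}(x,y,t)b_{0i}(y)\,dy+\int_0^t\!\!\int_H\partial_{y_k}G^{(i)}(x,y,t-s)(u_kb_i-b_ku_i)(y,s)\,dy\,ds,
\end{aligned}
$$

with summation over $j,k$. We abbreviate this as

$$
U(t)=\mathsf G_0(t)U_0+\int_0^t\mathsf G_1(t-s)(U\otimes U)(s)\,ds.\tag{2.1}
$$

A *mild solution* on $(0,T)$ is a field with $[U]_{2,(0,T)}<\infty$ that satisfies (2.1) almost everywhere. This formulation excludes the shear flows driven by a pressure gradient at infinity.

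We use the following published bounds. The first is due to Solonnikov [20, (2.38)] and the second to Kang, Lai, Lai and Tsai [11, Proposition 1.1]. For the heat kernels they are elementary.

$$
\begin{aligned}
|\mathsf G_0(x,y,t)|&\le Ct^{-n/2}e^{-|x-y|^2/4t}+C(|x-y|+\sqrt t)^{-n}e^{-cy_n^2/t},\\
|\mathsf G_1(x,y,t)|&\le C(|x-y|+\sqrt t)^{-n}\big[(|x-y|+\sqrt t)^{-1}+(y_n+\sqrt t)^{-1}\big].
\end{aligned}\tag{2.2}
$$

Put

$$
\beta(x,y)=(1+|x-y|)^{-1}+(1+y_n)^{-1},\qquad \omega(x,y)=(1+|x-y|)^{-n}\beta(x,y).
$$

For $j=0,1$ and $0<t\le T$, (2.2) gives

$$
|\mathsf G_j(x,y,t)|\le C_T\,t^{-j/2}(|x-y|+\sqrt t)^{-n}\beta(x,y).\tag{2.3}
$$

Integration in $y'$, followed by Cauchy–Schwarz in $y_n$, shows that $\sup_x\int_H\omega(x,y)\,dy<\infty$. Since $\omega$ varies by a bounded factor on unit scales,

$$
\sum_{Q'}\sup_{Q\times Q'}\omega\le C\qquad(Q\in\mathcal Q_1),\tag{2.4}
$$

where $Q'$ runs over the unit lattice cubes of $H$.

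### Approximate solutions

We prove the a priori estimates for the following finite-energy solutions, with smooth solenoidal data compactly supported in $H$.

- If $n=2$, $U$ solves (1.1), and we put $v=u$.
- If $n=3$, then $b=0$ and $u\cdot\nabla u$ is replaced by $v\cdot\nabla u$, where $v=\rho_\varepsilon*u$ and $0<\varepsilon\le1$.

Here $u$ is extended by zero, and $\rho\in C_c^\infty(H\cap B_1)$ is a nonnegative mollifier. Thus $v$ is divergence free and vanishes on $\Sigma$.

These *approximate solutions* are global. They satisfy $\|U(t)\|_{L^2}\le\|U(0)\|_{L^2}$ and, for every $T$,

$$
U\in H^1(0,T;L^2)\cap L^2(0,T;H^2)\cap C([0,T];H^1),\qquad\nabla p\in L^2(0,T;L^2).
$$

This is the classical strong solution theory; see [19] for the MHD argument. Indeed, the $H^2$ estimates for the Stokes and Laplace operators bound $\frac d{dt}\|\nabla U\|_2^2$ by $C\|U\|_2^2\|\nabla U\|_2^4$ when $n=2$, and by $C_\varepsilon\|u\|_2^2\|\nabla u\|_2^2$ when $n=3$. The energy identity and Gronwall's lemma then exclude blow-up. Approximate solutions satisfy (2.1) from any initial time, with $v_ku_j$ in place of $u_ku_j$.

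Write

$$
W=(u,b,v),\qquad F_{ij}=v_iu_j-b_ib_j,\qquad f_j=-\partial_iF_{ij}.
$$

Then

$$
\partial_tu-\Delta u+\nabla p=f,\qquad |F|\le C|W|^2,\qquad|f|\le C|W||\nabla W|,\qquad F_{nj}|_\Sigma=0.
$$

By Minkowski's inequality, $\|W(t)\|_{\rm ul}\le C\|U(t)\|_{\rm ul}$ and $E(W;R,T)\le CE(U;R,T)$.

In Sections 3–5, $U$ is an approximate solution and $E=E(U;R,T)$. No constant depends on $\varepsilon$ or on the total energy.

## 3. The wall shear

Let $\tau=\partial_nu'|_\Sigma$. For a matrix kernel $K$ on $H$, write

$$
(K\star f)(x')=\int_HK(z)f(x'-z',z_n)\,dz .
$$

**Lemma 3.** *For almost every $t$ and every $0<s\le t$,*

$$
\tau(t)=L_s\star u(t-s)+\int_0^sK_\sigma\star f(t-\sigma)\,d\sigma,\tag{3.1}
$$

*with kernels satisfying*

$$
|L_s(z)|\le Cs^{-1/2}(|z'|+\sqrt s)^{-n}e^{-z_n^2/8s},\tag{3.2}
$$

$$
|K_\sigma(z)|+(z_n+\sqrt\sigma)|\nabla K_\sigma(z)|\le C\sigma^{-1/2}(|z|+\sqrt\sigma)^{-n}.\tag{3.3}
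$$

*Proof.* Let $\Lambda$ and $S$ be the Fourier multipliers in $x'$ with symbols $|\xi|$ and $i\xi/|\xi|$. Put

$$
\pi=(\partial_n+\Lambda)p:=\partial_np-S\cdot\nabla'p\in L^2(H).
$$

Then $\nabla'p+S\partial_np=S\pi$. Since $\Delta p=\operatorname{div}f$,

$$
(\partial_n-\Lambda)(\pi-f_n)=\nabla'\cdot f'+\Lambda f_n .
$$

For $\xi\ne0$ this ordinary differential equation has exactly one square integrable solution. Hence

$$
(\pi-f_n)(x_n)=-\int_{x_n}^\infty e^{-(y-x_n)\Lambda}(\nabla'\cdot f'+\Lambda f_n)(y)\,dy .
$$

Define $m(D')f=S(\nabla'\cdot f'+\Lambda f_n)$. The symbol $m$ is homogeneous of degree one and smooth away from the origin. The field $w=u'+Su_n$ vanishes on $\Sigma$ and solves

$$
(\partial_t-\Delta)w=g:=f'+S(f_n-\pi)=f'+\int_{x_n}^\infty e^{-(y-x_n)\Lambda}m(D')f(y)\,dy,
$$

with $g\in L^2(0,T;L^2)$. Moreover $\partial_nw|_\Sigma=\tau$, because $\partial_nu_n=-\nabla'\cdot u'$ vanishes on $\Sigma$.

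Let $\gamma_\sigma$ be the one-dimensional heat kernel and $h_\sigma=-2\gamma_\sigma'$. The Dirichlet heat flow of a function $a$ at time $\sigma$ has normal derivative on $\Sigma$ equal to

$$
\mathcal T_\sigma a=\int_0^\infty h_\sigma(y)\,e^{\sigma\Delta'}a(\cdot,y)\,dy .
$$

For almost every $t$, Duhamel's integral for $w$ converges in $H^{7/4}(H)$. We may therefore take its normal derivative on $\Sigma$:

$$
\tau(t)=\mathcal T_sw(t-s)+\int_0^s\mathcal T_\sigma g(t-\sigma)\,d\sigma .
$$

We need one multiplier bound. If $\mu$ is homogeneous of degree $j\in\{1,2\}$ and smooth away from the origin, then for $d\ge0$,

$$
\big|\mathcal F^{-1}[\mu(\xi)e^{-d|\xi|-|\xi|^2}](z')\big|\le C_\mu(1+d+|z'|)^{-(n-1+j)}.\tag{3.4}
$$

Indeed, integration by parts bounds the dyadic piece $|\xi|\sim\lambda$ by $C_N\lambda^{n-1+j}(1+\lambda(1+d+|z'|))^{-N}$ for every $N$. These bounds sum to (3.4).

Integrating by parts in $y$ and using $\partial_nu_n=-\nabla'\cdot u'$, we find

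$$
\mathcal T_sw=\int_0^\infty e^{s\Delta'}\big[h_s(y)u'-2\gamma_s(y)S\,\nabla'\cdot u'\big](\cdot,y)\,dy=:L_s\star u .
$$

Estimate (3.2) follows from (3.4) with $d=0$, $j=1$, and scaling.

By Fubini's theorem, $\mathcal T_\sigma g=K_\sigma\star f$, where

$$
\widehat K_\sigma(\xi,y)\hat f=e^{-\sigma|\xi|^2}\Big[h_\sigma(y)\hat f'+\Big(\int_0^yh_\sigma(r)e^{-(y-r)|\xi|}dr\Big)m(\xi)\hat f\Big].
$$

Since $K_\sigma(z)=\sigma^{-(n+1)/2}K_1(z/\sqrt\sigma)$, it suffices to prove (3.3) for $\sigma=1$. The first term has Gaussian decay. For the second, use (3.4) and

$$
(1+y-r+|z'|)^{-1}\le(1+r)(1+y+|z'|)^{-1}\qquad(0\le r\le y).
$$

As $h_1$ decays rapidly, this gives $|K_1(z)|\le C(1+|z|)^{-n}$.

A derivative of the second term raises the degree of the symbol to two, which gives the bound $C(1+|z|)^{-n-1}$. The $y$-derivative also produces the term $h_1(y)\mathcal F^{-1}[me^{-|\xi|^2}](z')$. This is at most $C(1+y)^{-1}(1+|z|)^{-n}$, and (3.3) follows. ∎

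From now on let

$$
q=16\ \text{ if }n=2,\qquad q=4\ \text{ if }n=3,\qquad q'=\frac q{q-1}.
$$

**Lemma 4.** *Let $R\in\mathbb N$, and let $I\subset\mathbb R^{n-1}$ be a cube of side $R$. There is $\Theta\ge0$ with $\int_0^T\Theta\le C(1+T)E$ such that, for $0<s\le1$ and almost every $t<T$,*

$$
\|\tau(t)\|_{L^{q'}(I)}\le CR^{(n-1)(\frac12-\frac1q)}\min(s,t)^{-3/4}E^{1/2}+\int_0^{\min(s,t)}\sigma^{-3/4}\Theta(t-\sigma)\,d\sigma .
$$

*Proof.* Replacing $s$ by $\min(s,t)$, we may assume $s\le t$ and use (3.1).

For every $z'$, Cauchy–Schwarz on the intervals $j<y<j+1$ gives

$$
\int_0^\infty e^{-y^2/8s}\|u(\cdot,y,t-s)\|_{L^2(I-z')}\,dy\le Cs^{1/4}E^{1/2}.
$$

Also $\int(|z'|+\sqrt s)^{-n}dz'=Cs^{-1/2}$. By (3.2) and Minkowski's inequality,

$$
\|L_s\star u(t-s)\|_{L^2(I)}\le Cs^{-3/4}E^{1/2}.
$$

Hölder's inequality on $I$ gives the first term of the lemma.

For the forcing term, define for $z\in\overline H$

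$$
D(z,t)=\|W(t)\|^2_{H^1((I-z')\times(z_n,z_n+1))}.
$$

Then $\int_0^TD(z,t)\,dt\le C(1+T)E$ for every $z$. The trace inequality on unit cubes, summed over the slab, gives

$$
\sup_{z_n\le y\le z_n+1}\|W(\cdot,y,t)\|_{L^\ell(I-z')}\le CD(z,t)^{1/2}\qquad(2\le\ell\le4),
$$

with $C$ independent of $R$. Both $2q'$ and $2q/(q-2)$ lie in $[2,4]$. Hence, by Hölder's inequality,

$$
\begin{aligned}
\|F(\cdot,z_n,t)\|_{L^{q'}(I-z')}&\le CD(z,t),\\
\Big(\int_0^1\|f(\cdot,y,t)\|^2_{L^{q'}(I-z')}dy\Big)^{1/2}&\le CD(z',0,t).
\end{aligned}\tag{3.5}
$$

Let $\chi(z_n)$ be a smooth cutoff equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

In $((1-\chi)K_\sigma)\star f$, integrate by parts to move the derivative from $F$ to the kernel. By (3.3) and (3.5),

$$
\|((1-\chi)K_\sigma)\star f(t)\|_{L^{q'}(I)}\le C\sigma^{-1/2}\Theta_1(t),\qquad
\Theta_1(t)=\int_H\frac{D(z,t)\,dz}{(1+|z|)^n(1+z_n)}.
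$$

In the remaining part, use Cauchy–Schwarz in $z_n$ and (3.5). For $\sigma\le1$ this gives

$$
\|(\chi K_\sigma)\star f(t)\|_{L^{q'}(I)}\le C\sigma^{-1/2}\int_{\mathbb R^{n-1}}\frac{D(z',0,t)\,dz'}{(|z'|+\sqrt\sigma)^{n-1/2}}\le C\sigma^{-3/4}\Theta_2(t),
$$

where

$$
\Theta_2(t)=\sup_{|z'|\le1}D(z',0,t)+\int_{|z'|>1}\frac{D(z',0,t)}{|z'|^{n-1/2}}\,dz'.
$$

The weights in $\Theta_1$ and $\Theta_2$ are integrable. The supremum is at most the squared $H^1$ norm of $W(t)$ on one fixed cube in $\mathcal Q_{3R}$. So $\Theta=C(\Theta_1+\Theta_2)$ has the required properties. ∎

## 4. The pressure

Let $p_Q$ denote the mean of $p$ over $Q$, and put

$$
\Phi=\sup_{Q\in\mathcal Q_R}\int_0^T\|W\|_{L^4(Q)}^2\,dt .
$$

**Proposition 5.** *For $R\in\mathbb N$ and $Q\in\mathcal Q_R$,*

$$
\int_0^T\|p-p_Q\|_{L^2(Q)}\,dt\le C\Phi+C(1+T)\big(R^{7/8}E^{1/2}+R^{-1/16}E\big).\tag{4.1}
$$

*Moreover, $\|p-p_Q\|_{L^{5/4}(0,T;L^2(Q))}$ is bounded in terms of $R$, $T$ and $E$.*

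When $E\sim R^2$, the wall terms in (4.1) are $O((1+T)R^{2-1/16})$. This is the gain we need.

*Proof.* Let $g\in C_c^\infty(Q)$ have mean zero and $\|g\|_{L^2}=1$. Let $\varphi$ be the Newtonian potential of its even extension, so that $\Delta\varphi=g$ in $H$ and $\partial_n\varphi=0$ on $\Sigma$. Plancherel's theorem and Poincaré's inequality give

$$
\|\nabla^2\varphi\|_{L^2(H)}\le C,\qquad\|\nabla\varphi\|_{L^2(H)}\le CR.
$$

Since $g$ has mean zero, for $x\in\overline H$ with $\operatorname{dist}(x,Q)\ge R$ we also have

$$
|\nabla^j\varphi(x)|\le CR^{1+n/2}\operatorname{dist}(x,Q)^{1-n-j}\qquad(j=1,2).
$$

Let $I$ be the projection of $Q$ onto $\Sigma$. Put $Q_\alpha=(Q+R\alpha)\cap H$ for $\alpha\in\mathbb Z^n$, and $I_{\alpha'}=I+R\alpha'$ for $\alpha'\in\mathbb Z^{n-1}$. The bounds above and the scaled trace inequality yield

$$
\|\nabla^2\varphi\|_{L^2(Q_\alpha)}\le\frac C{(1+|\alpha|)^{n+1}},\qquad
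\|\nabla'\varphi\|_{L^q(I_{\alpha'})}\le\frac{CR^\nu}{(1+|\alpha'|)^{n}}.\tag{4.2}
$$

Here $\nu=1-\frac n2+\frac{n-1}q$, which equals $\frac1{16}$ for $n=2$ and $0$ for $n=3$.

Gradients of functions in $C_c^\infty(\overline H)$ are dense among square integrable gradients. Therefore

$$
\int_Hpg=-\int_H\nabla p\cdot\nabla\varphi,\qquad\int_H\partial_tu\cdot\nabla\varphi=0.
$$

Since $F_{nj}=0$ on $\Sigma$ and $\Delta u_j=\partial_i(\partial_iu_j-\partial_ju_i)$, integration by parts gives

$$
\int_Hf\cdot\nabla\varphi=\int_HF:\nabla^2\varphi,\qquad\int_H\Delta u\cdot\nabla\varphi=-\int_\Sigma\tau\cdot\nabla'\varphi .
$$

Substituting $\nabla p=f+\Delta u-\partial_tu$, we obtain

$$
\int_Hpg=-\int_HF:\nabla^2\varphi+\int_\Sigma\tau\cdot\nabla'\varphi .
$$

Take the supremum over $g$. By (4.2), for almost every $t$,

$$
\|p-p_Q\|_{L^2(Q)}\le C\sum_\alpha\frac{\|F\|_{L^2(Q_\alpha)}}{(1+|\alpha|)^{n+1}}+CR^\nu\sum_{\alpha'}\frac{\|\tau\|_{L^{q'}(I_{\alpha'})}}{(1+|\alpha'|)^n}.\tag{4.3}
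$$

Both sets of weights are summable. Each $Q_\alpha$ lies in a cube of $\mathcal Q_R$, so the first sum has time integral at most $C\Phi$. Since $\nu+(n-1)(\frac12-\frac1q)=\frac12$, Lemma 4 bounds the time integral of the second term by

$$
C(1+T)\big(R^{1/2}s^{-3/4}E^{1/2}+R^\nu s^{1/4}E\big).
$$

The choice $s=R^{-1/2}$ proves (4.1).

For the last assertion, take the $L^{5/4}(0,T)$ norm of (4.3). The inequality

$$
\|F\|_{L^2(Q)}\le C\|W\|_{L^2(Q)}^{2-n/2}\|W\|_{H^1(Q)}^{n/2}\qquad(Q\in\mathcal Q_R)
$$

controls the first sum in $L^{4/n}(0,T)$, and $4/n>5/4$. Lemma 4 and Young's inequality control the second sum, because $\sigma^{-3/4}\in L^{5/4}(0,1)$. ∎

## 5. The global energy estimate

**Proposition 6.** *Suppose $M\ge1$ and $\|U(0)\|_{\mathcal M}\le M$. For every $T>0$,*

$$
E(U;R,T)\le CM^2R^2\quad\text{whenever }R\ge CM^{16}\exp(CM^{2n-2}T).
$$

*Proof.* By rounding up, it suffices to treat $R\in\mathbb N$. Let $A(t)=\|U(t)\|_{\rm ul}$.

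*Step 1: the local energy inequality.* Multiply the equations by $2\phi U$, where $\phi\in C_c^\infty(\mathbb R^n\times\mathbb R)$. The boundary terms vanish, and

$$
\begin{aligned}
\int_H(\phi|U|^2)(t)+2\int_0^t\!\!\int_H\phi|\nabla U|^2
={}&\int_H(\phi|U|^2)(0)+\int_0^t\!\!\int_H|U|^2\partial_t\phi\\
&+\int_0^t\!\!\int_H\big(\mathcal J+2pu-\nabla|U|^2\big)\cdot\nabla\phi ,
\end{aligned}\tag{5.1}
$$

where $\mathcal J=|u|^2v+|b|^2u-2(u\cdot b)b$. Any function of time may be subtracted from $p$.

Given $Q\in\mathcal Q_R$, choose a time-independent $\phi$ with $0\le\phi\le1$, equal to $1$ on $Q$, supported in $3Q$, and with $|\nabla\phi|\le C/R$. The set $3Q\cap H$ lies in a cube of $\mathcal Q_{3R}$. On that cube, use Proposition 5 and $\int|W|^3\le\|W\|_{L^2}\|W\|_{L^4}^2$. Tripling $R$ increases $E$ and $\Phi$ by at most a factor $3^n$. Taking suprema over $t$ and $Q$, we get

$$
E\le C_0M^2R^2+\frac{C\sqrt T}RE+\frac CRE^{1/2}\Big[\Phi+(1+T)\big(R^{7/8}E^{1/2}+R^{-1/16}E\big)\Big],\tag{5.2}
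$$

where we may take $C_0\ge1$.

*Step 2: interpolation on unit cubes.* On each unit cube,

$$
\|W\|_{L^4}^4\le C\|W\|_{L^2}^{4-n}\|\nabla W\|_{L^2}^n+C\|W\|_{L^2}^4 .
$$

Sum over the unit cubes that tile $Q\in\mathcal Q_R$, using $\sum a_j^n\le(\sum a_j^2)^{n/2}$, and take square roots:

$$
\|W\|_{L^4(Q)}^2\le CA^{2-n/2}\|\nabla W\|_{L^2(Q)}^{n/2}+CA\|W\|_{L^2(Q)}.
$$

Hölder's inequality in time gives

$$
\Phi\le C\Big(\int_0^TA^2\Big)^{1-n/4}E^{n/4}+CE^{1/2}\int_0^TA .
$$

Put $Y(T)=R^{-2}E(U;R,T)$. Then (5.2) becomes

$$
\begin{aligned}
Y\le C_0M^2&+C\Big(\frac1{R^2}\int_0^TA^2\Big)^{1-\frac n4}Y^{\frac12+\frac n4}+C\Big(\frac1R\int_0^TA\Big)Y\\
&+C(1+T)R^{-1/16}\big(Y+Y^{3/2}\big).
\end{aligned}\tag{5.3}
$$

*Step 3: choice of the scale.* For a large constant $C_1$, define

$$
R_*(T)=C_1\Big[M^{16}(1+T)^{16}+M^{n-2}\Big(\int_0^TA^2\Big)^{1/2}+\int_0^TA\Big].
$$

Fix $T$ and an integer $R\ge R_*(T)$. The function $Y$ is continuous, because $U\in C([0,T];L^2)\cap L^2(0,T;H^1)$. Also $Y(0)\le M^2$.

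Suppose $Y(T')=2C_0M^2$ for some $T'\le T$. For both $n=2$ and $n=3$, inequality (5.3) at time $T'$ gives

$$
2C_0M^2\le C_0M^2+CC_1^{-1/16}M^2 ,
$$

with $C$ independent of $C_1$. This is false when $C_1$ is large. Fixing such a $C_1$, we conclude that

$$
E(U;R,T)\le2C_0M^2R^2\qquad\text{for all integers }R\ge R_*(T).\tag{5.4}
$$

*Step 4: a linear inequality for $A$.* Taking $R=\lceil R_*(T)\rceil$ in (5.4) gives

$$
A(T)\le CMR_*(T).\tag{5.5}
$$

For $\lambda\ge1$, let $X=\sup_{t\ge0}e^{-\lambda t}A(t)$. This is finite because the total energy is bounded. By the definition of $R_*$,

$$
R_*(T)\le Ce^{\lambda T}\big(M^{16}+M^{n-2}\lambda^{-1/2}X\big).
$$

So (5.5) yields $X\le CM^{17}+CM^{n-1}\lambda^{-1/2}X$.

Take $\lambda$ to be a large constant times $M^{2n-2}$. Then $X\le CM^{17}$, and hence $R_*(T)\le CM^{16}e^{\lambda T}$. Together with (5.4), this proves the proposition. ∎

## 6. Existence, and the proof of Theorem 2

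### Approximation of the data

Let $a$ be solenoidal with $\|a\|_{\mathcal M}<\infty$. Let $\chi_k(x)=\chi_1(x/k)$ be a smooth cutoff equal to $1$ on $B_k$ and supported in $B_{2k}$.

If $n=2$, write $a=\nabla^\perp\psi$ with $\psi|_\Sigma=0$, and set $a_k=\nabla^\perp(\chi_k\psi)$. Since $|\psi(x)|\le\int_0^{x_2}|a(x_1,y)|\,dy$, we have $\|\psi\nabla\chi_k\|_{\rm ul}\le C\|a\|_{\rm ul}$.

If $n=3$, set $a_k=\chi_ka-w_k$. Here $w_k\in H_0^1$ is Bogovskii's solution of $\operatorname{div}w_k=a\cdot\nabla\chi_k$ in $H\cap\{k<|x|<2k\}$, extended by zero. The right side has mean zero, and scaling gives

$$
\|w_k\|_{\mathcal M}\le\|w_k\|_{L^6}\le C\|\nabla w_k\|_{L^2}\le Ck^{-1}\|a\|_{L^2(H\cap B_{2k})}\le C\|a\|_{\mathcal M}.
$$

In both cases $\rho_{1/k}*a_k$ is smooth, solenoidal and compactly supported in $H$. Its $\mathcal M$-norm is at most $C\|a\|_{\mathcal M}$, and it converges to $a$ in $L^2_{\rm loc}(\overline H)$.

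### Passage to the limit

Approximate $u_0$ and $b_0$ in this way. Let $(U^k,p^k)$ be the corresponding approximate solutions, with $\varepsilon=1/k$ if $n=3$. Normalize $p^k$ to have mean zero on $(0,1)^n$.

Fix $T$ and a cube $Q\subset H$, which may touch $\Sigma$. By Propositions 5 and 6:

- $U^k$ is bounded in $L^\infty(0,T;L^2(Q))\cap L^2(0,T;H^1(Q))$, and hence in $L^{10/3}(Q\times(0,T))$;
- $p^k$ is bounded in $L^{5/4}(0,T;L^2(Q))$.

The equations then bound $\partial_tU^k$ in $L^{5/4}(0,T;H^{-1}(Q))$. The Aubin–Lions–Simon lemma, interpolation and a diagonal argument give a subsequence such that, for all $Q$ and $T$,

$$
U^k\to U\quad\text{in }C([0,T];H^{-1}(Q))\cap L^5(0,T;L^2(Q))\cap L^3(Q\times(0,T)).
$$

Along this subsequence $v^k\to u$ in $L^3(Q\times(0,T))$, and we may assume that $\nabla U^k$ and $p^k$ converge weakly in the spaces above. Moreover $U^k(t)\rightharpoonup U(t)$ in $L^2(Q)$ for every $t$. The limit is weakly continuous, with $U(0)=U_0$.

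Thus $(U,p)$ solves the equations in the sense of distributions, $u$ has zero trace, and $U$ satisfies the bound of Proposition 6.

Every term on the right of (5.1) converges. By lower semicontinuity, the limit satisfies (5.1) with "$\le$" for every $t$ and every $\phi\ge0$. In particular,

$$
\limsup_{t\to0}\int_H\phi|U(t)|^2\le\int_H\phi|U_0|^2
$$

for time-independent $\phi\ge0$. Together with weak continuity, this gives $U(t)\to U_0$ in $L^2_{\rm loc}(\overline H)$.

It remains to pass to the limit in (2.1). For $\zeta\in C_c(H\times(0,T))$, the bound (2.3) gives

$$
\int_s^T\!\!\int_H|\zeta(x,t)|\,|\mathsf G_j(x,y,t-s)|\,dx\,dt\le C_{\zeta,T}\,\omega(0,y)\qquad(0\le s<T,\ j=0,1).
$$

Here the singularity at $x=y$ contributes only the integrable factor $(t-s)^{-j/2}\log(2+(t-s)^{-1})$.

The data converge in $L^1(Q')$, and the quadratic terms converge in $L^1(Q'\times(0,T))$, for each unit cube $Q'$. Their norms are bounded uniformly in $k$ and $Q'$. By (2.4) and dominated convergence, (2.1) tested against $\zeta$ passes to the limit. So $U$ is a mild solution.

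This proves Theorem 2. It also proves Theorem 1(a), except for (1.3).

## 7. Proof of Theorem 1

Let $n=2$. By (1.2) and Ladyzhenskaya's inequality, $[U]_{4,(0,T)}<\infty$ for every $T$. This norm need not become small on short time intervals, because the supremum over cubes is outside the time integral. The next lemma deals with this by using a different partition of time for each cube.

### A uniformly local Gronwall lemma

On an interval $J=(t_0,t_0+\delta)$, define

$$
\mathcal Kh(x,t)=\int_{t_0}^t\!\!\int_H\kappa(x,y,t-s)h(y,s)\,dy\,ds,\qquad
\kappa(x,y,t)=\frac{\beta(x,y)}{\sqrt t\,(|x-y|+\sqrt t)^2}.
$$

**Lemma 7.** *Let $\ell\in\{4,12\}$ and $\frac1r=\frac1\ell+\frac14$.*

*(i) We have $[\mathcal Kh]_{\ell,J}\le C(1+\delta^{1/4})[h]_{r,J}$.*

*(ii) There is an absolute constant $C_*$ with the following property. Let $g,w,w_0\ge0$ satisfy $w\le w_0+\mathcal K(gw)$ on $H\times J$, with $[g]_{4,J}\le N$ and $[w]_{\ell,J}<\infty$. If $\delta\le e^{-C_*(1+N)^4}$, then*

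$$
[w]_{\ell,J}\le e^{C_*(1+N)^4}[w_0]_{\ell,J}.
$$

*Proof.* We have $\beta\le2$, and the $L^{4/3}(\mathbb R^2)$ norm of $t^{-1/2}(|z|+\sqrt t)^{-2}$ is $Ct^{-3/4}$. Young's inequality in space and the Hardy–Littlewood–Sobolev inequality in time give

$$
\|\mathcal Kh\|_{L^\ell(H\times(t_0,t))}\le C\|h\|_{L^r(H\times(t_0,t))}.\tag{7.1}
$$

Let $\mathcal K'$ be the operator with kernel $\kappa\min(1,|x-y|)$. This kernel is at most

$$
Ct^{-1/2}(1+|x-y|^{-1})\,\omega(x,y).
$$

On each pair of unit cubes, apply Young's inequality in space-time with kernel exponent $4/3$. Summing by (2.4), we get

$$
[\mathcal K'h]_{\ell,J}\le C\delta^{1/4}[h]_{r,J}.\tag{7.2}
$$

Fix $Q\in\mathcal Q_1$ and a Lipschitz cutoff $0\le\eta\le1$ that equals $1$ on $Q$ and is supported in $3Q$. For $h\ge0$,

$$
\eta\,\mathcal Kh\le\mathcal K(\eta h)+C\mathbf 1_{3Q}\,\mathcal K'h.\tag{7.3}
$$

Estimates (7.1)–(7.3) prove (i).

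For (ii), the same estimates give

$$
\|\eta w\|_{L^\ell(H\times(t_0,t))}\le B+C_2\|g\eta w\|_{L^r(H\times(t_0,t))},
$$

where $B=C[w_0]_{\ell,J}+C\delta^{1/4}N[w]_{\ell,J}$.

Divide $J$ into at most $C(1+N)^4$ intervals $(t_{i-1},t_i)$ such that

$$
C_2\|g\|_{L^4((3Q\cap H)\times(t_{i-1},t_i))}\le\tfrac12.
$$

The finite numbers $a_i=\|\eta w\|_{L^\ell(H\times(t_0,t_i))}$ satisfy $a_i\le B+\frac12\sum_{j\le i}a_j$. Hence $a_i\le2^iB$.

The partition depends on $Q$, but the bound on the number of intervals does not. Taking the supremum over $Q$ gives

$$
[w]_{\ell,J}\le e^{C(1+N)^4}\big([w_0]_{\ell,J}+\delta^{1/4}[w]_{\ell,J}\big).
$$

For $C_*$ large, the last term can be absorbed. ∎

### Uniqueness and Lipschitz dependence

Let $U$ and $\widetilde U$ be mild solutions with $[U]_{4,(0,T)}+[\widetilde U]_{4,(0,T)}\le N$. By (2.3), $w=|U-\widetilde U|$ satisfies

$$
w\le|\mathsf G_0(t)(U_0-\widetilde U_0)|+\mathcal K(gw),\qquad g=C_T(|U|+|\widetilde U|).
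$$

Divide $(0,T)$ into finitely many intervals short enough for Lemma 7(ii) with $\ell=4$. On each interval, include the contribution of earlier times in $w_0$ and bound it by Lemma 7(i). Induction gives

$$
[U-\widetilde U]_{4,(0,T)}\le C(N,T)\,[\mathsf G_0(\cdot)(U_0-\widetilde U_0)]_{4,(0,T)}.
$$

This proves uniqueness.

For Lipschitz dependence, it remains to show that $[\mathsf G_0(\cdot)a]_{4,(0,T)}\le C_T\|a\|_{\rm ul}$ for solenoidal velocity or magnetic data $a$.

Fix $Q\in\mathcal Q_1$ and write $a=\nabla^\perp\psi$. Normalize $\psi$ to vanish on $\Sigma$ if $\overline{5Q}$ meets $\Sigma$, and to have mean zero on $5Q$ otherwise. Let $a^1=\nabla^\perp(\chi\psi)$, where $\chi\in C_c^\infty(5Q)$ equals $1$ on $3Q$. Then $a^1$ is solenoidal, and Poincaré's inequality gives $\|a^1\|_{L^2}\le C\|a\|_{\rm ul}$.

The linear energy identity and Ladyzhenskaya's inequality give

$$
\|\mathsf G_0(\cdot)a^1\|_{L^4(H\times(0,T))}\le C_T\|a\|_{\rm ul}.
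$$

The field $a-a^1$ vanishes on $3Q\cap H$. So (2.3) and (2.4) give $|\mathsf G_0(t)(a-a^1)|\le C_T\|a\|_{\rm ul}$ on $Q$. This proves (b).

### Boundedness

It suffices to prove (1.3) for approximate solutions, since the bound passes to weak limits. For these solutions $[U]_{12,J}<\infty$ on every bounded interval $J$, because $U\in C([0,T];H^1)$.

For $0<t\le1$, $\theta>1$ and any unit cube $Q'$, direct integration gives

$$
\|\kappa(x,\cdot,t)\|_{L^\theta(Q')}\le C_\theta\,t^{-\frac32+\frac1\theta}\sup_{Q'}\omega(x,\cdot).\tag{7.4}
$$

With $\theta=2$, this and (2.3)–(2.4) show that $\|\mathsf G_0(t)a\|_{L^\infty}\le Ct^{-1/2}\|a\|_{\rm ul}$ for $t\le1$.

Fix $t_*\ge1$. Proposition 6 gives

$$
[U]_{4,(t_*-1,t_*)}+\sup_{t\le t_*}\|U(t)\|_{\rm ul}\le N:=CM^{17}e^{CM^2t_*}.
$$

Let $\delta=e^{-CN^4}$ with $C$ large. Put $t_0=t_*-\delta$, $J=(t_0,t_*)$ and $w=(t-t_0)|U|$. Multiply (2.1), started at time $t_0$, by $t-t_0=(t-s)+(s-t_0)$. This gives

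$$
w\le w_0+\mathcal K(C|U|w),
$$

where

$$
w_0=(t-t_0)|\mathsf G_0(t-t_0)U(t_0)|+C\int_{t_0}^t\!\!\int_H(t-s)\,\kappa(x,y,t-s)|U(y,s)|^2\,dy\,ds .
$$

By (7.4) with $\theta=2$ and (2.4), $w_0\le CN^2$. Lemma 7(ii) with $\ell=12$ now gives $[w]_{12,J}\le e^{CN^4}$. Consequently, with a larger $C$,

$$
[U]_{12,J'}\le e^{CN^4},\qquad J'=(t_*-\delta/2,\,t_*).
$$

Use (2.1) once more, started at time $t_*-\delta/2$. For $\theta=6/5$, the power of $t$ in (7.4) is $t^{-2/3}$, which lies in $L^{6/5}(0,1)$. Hölder's inequality and (2.4) therefore give

$$
\|U(t_*)\|_{L^\infty}\le C\delta^{-1/2}N+C[U]_{12,J'}^2\le e^{CN^4}.
$$

This proves (1.3) for $t\ge1$.

For $t<1$, put $\lambda=\sqrt t$ and $U_\lambda(x,s)=\lambda U(\lambda x,\lambda^2s)$. This is again an approximate solution. Since $n=2$ and $\lambda\le1$, we have $\|U_\lambda(0)\|_{\rm ul}\le\|U(0)\|_{\rm ul}$. The bound for $U_\lambda(1)$ gives (1.3) at time $t$. This completes (a).

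### Bounded data

By scaling, we may assume $\|U_0\|_{L^\infty}=1$. From (2.2),

$$
\int_H|\mathsf G_j(x,y,t)|\,dy\le Ct^{-j/2}\qquad(j=0,1).
$$

The contraction principle gives a mild solution bounded by $C$ on an interval $(0,c)$, where $c>0$ is an absolute constant. By (b), it coincides with $U$. For $t\ge c$, use (1.3). This proves (c), and Theorem 1. ∎

## 8. The whole space

Both theorems hold with $H$ replaced by $\mathbb R^n$, with the following changes in the proofs.

- Section 3 is not needed, and the wall term in (4.3) is absent.
- In (2.1), $\mathsf G_0$ is the heat kernel, and $\mathsf G_1$ consists of gradients of the Oseen and heat kernels. They satisfy (2.3) with $\beta=(1+|x-y|)^{-1}$, as well as $\int|\mathsf G_j|\,dy\le Ct^{-j/2}$.
- In Section 6, normalize $\psi$ to have mean zero on $(0,1)^2$. Poincaré's inequality along a chain of unit squares then gives $\|\psi\nabla\chi_k\|_{\rm ul}\le C\|a\|_{\rm ul}$.

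The rest of the argument is unchanged.
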